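\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[An elastic beam on a viscous fluid]{Absence of contact and long time behavior for a perfectly elastic beam on a two-dimensional viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a two-dimensional Navier--Stokes fluid lying between a rigid bottom and an Euler--Bernoulli beam that has no internal damping. We first prove that the beam cannot touch the bottom in finite time. This holds for every finite energy weak solution, under any square integrable load, for periodic and for clamped beams. We then prove that an unloaded periodic beam stays uniformly away from the bottom and converges to the flat state.

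The known no-contact estimate uses the internal damping of the beam to absorb its inertia. We replace it by a Lyapunov functional built on an auxiliary steady flow, whose time derivative is controlled by the viscosity of the fluid.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about a viscous incompressible fluid that fills the region
\[
\Omega(t):=\{(x,y): x\in I,\ 0<y<h(t,x)\}
\]
below an elastic beam of height $h$. The velocity $u=(u_1,u_2)$, the pressure $p$ and the height solve
\begin{equation}\label{sys}
\begin{cases}
u_t+u\cdot\nabla u=\Delta u-\nabla p,\qquad \nabla\cdot u=0 &\text{in }\Omega(t),\\
h_{tt}+h_{xxxx}-\alpha h_{xx}=g-e_2\cdot\big(\sigma|_{y=h}\,(-h_x,1)^T\big) &\text{in } I,
\end{cases}
\end{equation}
where $\sigma=\nabla u+\nabla u^T-p\,\mathrm{Id}$, with the no-slip conditions
\begin{equation}\label{bc}
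u(t,x,0)=0,\qquad u(t,x,h(t,x))=(0,h_t(t,x)).
\end{equation}
The constant $\alpha\ge0$ is the tension of the beam and $g=g(t,x)$ is a given load. The two densities, the viscosity and the bending stiffness are set equal to $1$. We treat two lateral conditions:
\begin{itemize}
\item[(P)] the periodic case, $I=\mathbb R/\Z$;
\item[(C)] the clamped case, $I=(0,1)$, with $h=1$, $h_x=0$ and $u=0$ at $x=0$ and $x=1$.
\end{itemize}
The initial height $h_0$ is strictly positive. We ask whether $h$ can reach zero. If it does, the fluid domain degenerates and \eqref{sys} loses its classical meaning.

\subsection{An overview of earlier work}
Weak solutions of fluid--plate systems were constructed in \cite{CDEG} for a damped structure and in \cite{Gra} for an undamped one; see also \cite{MC}. These solutions exist up to the first contact. Local strong solutions of related models were obtained in \cite{BdV,GHL,BT}.

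A smooth rigid disc in a planar viscous fluid with no-slip conditions does not reach a wall in finite time \cite{Hes,Hil}. A beam is harder to treat, because the shape of the gap is itself unknown. Grandmont and Hillairet \cite{GH} overcame this for a periodic \emph{viscoelastic} beam, whose equation contains an additional term $-\gamma h_{txx}$ with $\gamma>0$. They proved that there is no contact and that strong solutions are global. Their distance estimate needs $\gamma>0$.

For the perfectly elastic beam, $\gamma=0$, the question has to our knowledge remained open. Casanova, Grandmont and Hillairet \cite{CGH} obtained global weak solutions by designing a formulation that allows contact. Schwarzacher and Su \cite{SS} proved that strong solutions with large data persist until the geometry degenerates. No-contact theorems that assume additional regularity of the solution are given in \cite{BR} for a compressible fluid and in \cite{BKLM} in three dimensions. Here we exclude contact for \eqref{sys} using only the regularity provided by the energy.

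\subsection{Observations on the energy structure}\label{obs}
Define the energy and the dissipation by
\[
E:=\frac12\int_{\Omega(t)}|u|^2+\frac12\int_I\big(h_t^2+h_{xx}^2+\alpha h_x^2\big),\qquad D^2:=\int_{\Omega(t)}|\nabla u|^2 .
\]
Smooth solutions with $g=0$ satisfy $E'=-D^2$. This says nothing about $\min h$, and the dissipation sees only the velocity.

Park \cite{Park} met the second difficulty in the Boussinesq system without thermal diffusion. He compares $u$ with an auxiliary field $v$ that solves a \emph{steady} Stokes problem determined by the current density, and adds $\frac12\int|u-v|^2$ to a multiple of the energy. The steady problem is smoothing, so $v_t$ is bounded by the dissipation, and the sum is a Lyapunov functional \cite[Section 3]{Park}. We carry this idea over to \eqref{sys}. The task is to find the right steady problem.

In a thin gap, a steady Stokes flow with horizontal flux $q$ is close to the Poiseuille field
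\[
v=(\Phi_y,-\Phi_x),\qquad \Phi=q\,\chi(y/h),\qquad \chi(s)=3s^2-2s^3 .
\]
Grandmont and Hillairet test \eqref{sys} with this field for $q=h_x$. The viscous term then produces the time derivative of
\[
N:=\int\frac{dx}{h},
\]
the Bernis--Friedman entropy of the thin film equation \cite{BF}. A bound on $N$ and $E$ keeps $h$ away from zero. However, the inertia of the beam produces $\int h_{tx}^2$ with the unfavorable sign. The fluid controls only half a derivative of $h_t$, and this is why $\gamma>0$ is needed.

We instead let $q$ solve, at each time, the steady equation
\begin{equation}\label{aux}
q+\varepsilon h^3q_{xxxx}=h_x
\end{equation}
for a small fixed $\varepsilon$. After multiplication by $12h^{-3}$, this is the lubrication law for a flow driven by the fictitious pressure $6h^{-2}$, with an added fourth order friction.

The weight $h^3$ is chosen to match the dissipation. Let $Q=\int_0^hu_1\,dy$ be the true flux, so that $h_t=-Q_x$ and $\int Q^2h^{-3}\le D^2$. If we freeze the coefficient in \eqref{aux}, the inertial term at frequency $k$ becomes
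\[
\frac{k^4|\widehat Q|^2}{1+\varepsilon h^3k^4}\le\frac{|\widehat Q|^2}{\varepsilon h^3},
\]
which the fluid does control. The price is an error $\int Q(q-h_x)h^{-3}$ in the derivative of $N$. It is paid for by the bending term, which by \eqref{aux} equals
\begin{equation}\label{G}
G:=\int h_xq_{xxxx}=\int q_{xx}^2+\frac1\varepsilon\int\frac{(q-h_x)^2}{h^3}.
\end{equation}
Freezing the coefficient is reasonable because \eqref{aux} smooths on the scale $\varepsilon^{1/4}h^{3/4}$, while a positive function of finite bending energy varies on the longer scale $h^{2/3}$. Section~\ref{lyap} makes this rigorous. For smooth solutions in case (P) with $g=0$, the outcome is that for a large constant $\Lambda$,
\[
\frac{d}{dt}\Big(\Lambda E+6N+\int_{\Omega(t)}u\cdot v-\int h_tq_x\Big)\le-\frac12\,(D^2+G).
\]
The last two terms in the functional play the role of the mixed term in Park's $\frac12\int|u-v|^2$.

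\subsection{Main results on contact and on the long time behavior}
Weak solutions on $[0,T)$ are defined in Definition~\ref{weak}. They satisfy the energy inequality with initial energy $E_0$, and $h(t)>0$ for $t<T$. Nothing is assumed about $\min h(t)$ as $t\to T$. The mean height $m:=\int_Ih_0$ is conserved.

\begin{theorem}\label{thm1}
Consider case \textup{(P)} or \textup{(C)}. Let $T<\infty$ and $g\in L^2((0,T)\times I)$. Every weak solution on $[0,T)$ satisfies
\[
\inf_{[0,T)\times I}h\ge c>0,
\]
where $c$ depends only on $\alpha$, $E_0$, $m$, $\min h_0$, $T$ and $\|g\|_{L^2}$. If $g=0$, then $h(t,x)\ge c(1+t)^{-3}$ with $c>0$ independent of $T$.
\end{theorem}

\begin{remark}
In the clamped case the lower bound cannot be uniform in time. If $\alpha=0$, $g=0$ and $m\le7/15$, every global weak solution has $\inf_{t,x}h=0$; see Proposition~\ref{inf}.
\end{remark}

For a periodic beam without load the gap does not close even in infinite time.

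\begin{theorem}\label{thm2}
Consider case \textup{(P)} with $g=0$. There are positive constants $c,C,\lambda$, depending only on $\alpha$, $E_0$, $m$ and $\min h_0$, with the following properties. Every weak solution on $[0,T)$, $T\le\infty$, satisfies $h\ge c$. If $T=\infty$, then
\[
\int_0^\infty E(t)\,dt\le CE_0,\qquad \lim_{t\to\infty}\|h(t)-m\|_{C^1}=0 .
\]
If in addition
\begin{equation}\label{strong}
E(t)+\int_s^tD^2\le E(s)\qquad\text{for a.e. $s>0$ and a.e. $t>s$},
\end{equation}
then $E(t)\le CE_0e^{-\lambda t}$ for a.e. $t>0$.
\end{theorem}

We combine this with the existence theorem of \cite{CGH}, which concerns case (P) with $g=0$. Let $h_0\in H^2$ be positive, let $h_1\in L^2$ be the initial velocity of the beam, and let $u_0\in L^2(\Omega(0))$ be divergence free, with the normal traces required by \eqref{bc}. The theorem provides a global finite energy solution with $h$ continuous and nonnegative. Before the first zero of $h$, it is a weak solution in our sense. A finite first contact time would contradict Theorem~\ref{thm2}, and we obtain the following.

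\begin{corollary}
For all such data, \eqref{sys}--\eqref{bc} has a global weak solution that stays uniformly away from the bottom. The solutions constructed in \cite{CGH} never make contact.
\end{corollary}

\begin{remark}
Strong solutions are weak solutions and satisfy \eqref{strong}. Both theorems therefore apply to them, and contact is ruled out as a cause of their breakdown. We do not prove \eqref{strong} for general weak solutions; it is used only for the exponential rate.
\end{remark}

\begin{remark}
No smallness is required, and other positive values of the physical parameters change only the constants. The bending stiffness and the dimension are used in an essential way, through Lemma~\ref{geom}. The proof does not cover a string without bending stiffness, or a plate over a three-dimensional fluid.
\end{remark}

\subsection{Organization of the paper}
Section~\ref{prel} defines weak solutions and collects consequences of the energy bound. The Lyapunov functional is constructed in Section~\ref{lyap}. Theorem~\ref{thm1} is proved in Section~\ref{contact} and Theorem~\ref{thm2} in Section~\ref{long}. Appendix~\ref{ode} contains an elementary decay lemma.

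\subsection{Notations}
From Section~\ref{refl} on, $\T$ is a circle of length $1$ or $2$. An integral with no domain is over $\T$, and $\|\cdot\|$ and $\|\cdot\|_\infty$ are the norms of $L^2(\T)$ and $L^\infty(\T)$. We write $\Omega$ for $\Omega(t)$. In Sections~\ref{prel} and~\ref{lyap}, the positive constants $C,c$ depend only on $\alpha$, $m$ and the number $K$ in \eqref{K}. They never depend on $T$ or on a lower bound for $h$.

\section{Preliminaries}\label{prel}

\subsection{Weak solutions}
\begin{definition}\label{weak}
Let $0<T\le\infty$. A pair $(u,h)$ is a weak solution on $[0,T)$ if the following hold for every $T'<T$.
\begin{enumerate}
\item $h\in L^\infty(0,T';H^2(I))\cap W^{1,\infty}(0,T';L^2(I))$, $h(0)=h_0$, and $h>0$ on $[0,T']\times\overline I$.
\item $\|u\|_{L^2(\Omega(t))}\in L^\infty(0,T')$ and $D\in L^2(0,T')$. For a.e. $t$, the field $u(t)\in H^1(\Omega(t))$ is divergence free, and \eqref{bc} and the lateral conditions hold in the sense of traces.
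\item Let $\varphi$ be a smooth divergence free field, compactly supported in $0<t<T$, that vanishes near $y=0$ and equals $(0,b(t,x))$ near the graph of $h$. In case (C), let it also vanish near $x=0$ and $x=1$. Then
\begin{equation}\label{wf}
\int_0^T\!\Big[\int_{\Omega(t)}\!\big(u\cdot\varphi_t+u\otimes u:\nabla\varphi-\nabla u:\nabla\varphi\big)
+\int_I\big(h_tb_t-h_{xx}b_{xx}-\alpha h_xb_x+gb\big)\Big]dt=0 .
\end{equation}
\item For a.e. $t\in(0,T)$, we have $E(t)+\int_0^tD^2\le E_0+\int_0^t\int_Igh_t$.
\end{enumerate}
\end{definition}

Since $u$ and $\varphi$ are divergence free and $u_1=\varphi_1=0$ on $\partial\Omega$, we have $\int_\Omega\nabla u^T:\nabla\varphi=0$. Thus \eqref{wf} agrees with the formulation based on the symmetric stress. The initial velocities will enter only through $E_0$, so we have left them out of \eqref{wf}. By interpolation, $h$ is continuous in time with values in $C^1(\overline I)$.

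\subsection{Consequences of the energy bound}\label{refl}
In case (P) put $\T=\mathbb R/\Z$. In case (C) put $\T=\mathbb R/2\Z$, and extend $h,g,u_2$ evenly and $u_1$ oddly in $x$. By the lateral conditions, $h(t)\in H^2(\T)$ and $u(t)$ is a divergence free $H^1$ field on the doubled domain. Identity \eqref{wf} then holds over $\T$ for test fields that vanish near $x\in\Z$. From now on $\Omega$, $E$, $D$ and $N$ refer to $\T$, and we assume
\begin{equation}\label{K}
\operatorname*{ess\,sup}_{0<t<T}E(t)+\int_0^TD^2\,dt\le K .
\end{equation}

Let $Q:=\int_0^hu_1\,dy$. The divergence theorem and \eqref{bc} give $\int Q\eta_x=\int h_t\eta$ for all smooth $\eta=\eta(x)$. Hence
\begin{equation}\label{flux}
h_t+Q_x=0,\qquad N'=2\int\frac{Qh_x}{h^3}.
\end{equation}
In particular the mean of $h$ is always $m$.

The first lemma contains a known inequality for positive functions (see \cite{LV}), whose short proof we include.

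\begin{lemma}\label{geom}
For all $t<T$,
\[
h\le C,\qquad |h_x|\le Ch^{1/3},\qquad \int\frac{h_x^4}{h^2}\le C,\qquad \min h\ge cN^{-3}.
\]
\end{lemma}

\begin{proof}
We have $\|h_{xx}\|^2\le2K$, and $h_x$ vanishes somewhere. So $|h_x|\le C$ and $h\le C$. Integrating
\[
\Big(\frac{h_x^3}{h}\Big)_x=3\frac{h_x^2}{h}h_{xx}-\frac{h_x^4}{h^2}
\]
over $\T$ and using the Cauchy--Schwarz inequality gives $\int h_x^4h^{-2}\le9\|h_{xx}\|^2$. Integrating the same identity from a zero of $h_x$ then gives $|h_x|^3/h\le18\|h_{xx}\|^2$.

It follows that $h^{2/3}$ has Lipschitz constant at most $C$. With $\delta=\min h$, we therefore have $h\le2\delta$ on an interval of length $c\delta^{2/3}$. Hence $N\ge c\delta^{-1/3}$.
\end{proof}

\begin{lemma}\label{vel}
For a.e. $t$,
\[
\int_\Omega\frac{|u|^2}{h^2}+\int_\Omega|u|^2+\int\frac{Q^2}{h^3}+\|h_t\|^2\le CD^2,\qquad \|u_1u_2\|_{L^2(\Omega)}\le CD .
\]
\end{lemma}

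\begin{proof}
Since $u=0$ at $y=0$, for a.e. $x$ we have $\sup_y|u|^2\le h\int_0^h|u_y|^2dy$. This and $h\le C$ give the first estimate.

For the second, extend $u_1\in H^1_0(\Omega)$ by zero. The one-dimensional Agmon inequalities give
\[
\sup_x\int u_1^2\,dy\le C\|u\|_{L^2(\Omega)}\big(\|u\|_{L^2(\Omega)}+D\big),\qquad \int\sup_yu_2^2\,dx\le2\|u\|_{L^2(\Omega)}D .
\]
The product of the left sides bounds $\int_\Omega u_1^2u_2^2$. We conclude using $\|u\|_{L^2(\Omega)}\le CD$ and $\|u\|_{L^2(\Omega)}^2\le2K$.
\end{proof}

\section{Lyapunov functional in the fluid--beam system}\label{lyap}

\subsection{Testing with Poiseuille fields}
We call a flux $r=r(t,x)$ \emph{admissible} if
\[
r\in L^2_{loc}(0,T;H^3(\T))\cap H^1_{loc}(0,T;H^1(\T))
\]
and, in case (C), $r$ vanishes for $x$ in a fixed neighborhood of $\Z$. Such an $r$ is continuous in time with values in $H^2$. With $\chi(s)=3s^2-2s^3$, put
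\[
\Phi:=r\chi(y/h),\qquad v:=(\Phi_y,-\Phi_x),\qquad P[r]:=\int_\Omega u\cdot v-\int h_tr_x .
\]
The field $v$ vanishes on the bottom and equals $(0,-r_x)$ on the beam.

\begin{lemma}\label{test}
If $r$ is admissible, then in the sense of distributions on $(0,T)$,
\begin{equation}\label{id}
\frac{d}{dt}P[r]+12\int\frac{Qr}{h^3}-\int h_{xx}r_{xxx}-\alpha\int h_xr_{xx}+\int h_tr_{xt}+\int gr_x=R[r],
\end{equation}
where
\begin{align}
|R[r]|&\le CD\big(\|r_{xx}\|+\|h^{-1/2}r\|_\infty+\|r_t\|\big)+CD^2\big(\|r\|_\infty+\|hr_x\|_\infty\big),\label{R}\\
|P[r]|&\le CE^{1/2}\big(\|h^{-1/2}r\|+\|r_x\|\big).\label{P}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Approximation.} Fix $\vartheta\in C_c^\infty(0,T)$. We work near its support, where $h$ has a positive lower bound. Mollifying $h$ and subtracting small constants, we find smooth functions $h_n<h$ with
\[
h_n\to h\quad\text{in }C_tC^1_x\cap L^2_tH^2_x\cap H^1_tL^2_x .
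\]
Let $r_n$ be mollifications of $r$, so that $r_n\to r$ in $L^2_tH^3_x\cap H^1_tH^1_x\cap C_tH^2_x$. Choose smooth functions $\chi_n$, bounded in $C^2$, that vanish near $0$, equal $1$ on $[1,\infty)$, and converge to $\chi$ in $C^2_{loc}(0,1)$. This is possible since $\chi'(0)=\chi'(1)=0$.

Put $\Phi_n=r_n\chi_n(y/h_n)$ and $v_n=(\partial_y\Phi_n,-\partial_x\Phi_n)$. Then $\vartheta v_n$ is allowed in \eqref{wf}, with $b=-\vartheta\,\partial_xr_n$. With $\omega=\partial_xu_2-\partial_yu_1$, integration by parts and \eqref{bc} give
\[
\int_\Omega u\cdot\partial_tv_n=\int_\Omega\omega\,\partial_t\Phi_n+\int h_th_x\,\partial_tr_n .
\]
By dominated convergence, $\Phi_n\to\Phi$ in $L^2_tH^2(\Omega)$ and $\partial_t\Phi_n\to\Phi_t$ in $L^2_tL^2(\Omega)$. Moreover $u\otimes u\in L^2_tL^2(\Omega)$ by Ladyzhenskaya's inequality, as the domains are uniformly Lipschitz on the times considered. Passing to the limit in \eqref{wf}, we get
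\begin{align*}
\frac d{dt}P[r]={}&\int_\Omega\omega\Phi_t+\int h_th_xr_t+\int_\Omega u\otimes u:\nabla v-\int_\Omega\nabla u:\nabla v\\
&-\int h_tr_{xt}+\int h_{xx}r_{xxx}+\alpha\int h_xr_{xx}-\int gr_x .
\end{align*}

\textbf{The viscous term.} Since $\partial_yu_2=-\partial_xu_1$,
\[
\nabla u:\nabla v=\partial_yu_1\,\Phi_{yy}+2\partial_xu_1\,\Phi_{xy}-\partial_xu_2\,\Phi_{xx}.
\]
Because $u_1\in H^1_0(\Omega)$ and $\Phi_x\in H^1(\Omega)$, we have $\int_\Omega\partial_xu_1\Phi_{xy}=\int_\Omega\partial_yu_1\Phi_{xx}$. Because $\Phi_{yyy}=-12rh^{-3}$, an integration by parts in $y$ gives $\int_0^h\partial_yu_1\Phi_{yy}\,dy=12Qrh^{-3}$. This proves \eqref{id} with
\[
R[r]=\int_\Omega\omega\Phi_t+\int h_th_xr_t+\int_\Omega u\otimes u:\nabla v-\int_\Omega(2\partial_yu_1-\partial_xu_2)\Phi_{xx}.
\]

\textbf{Proof of \eqref{R} and \eqref{P}.} Let $A=\|r_{xx}\|+\|h^{-1/2}r\|_\infty$, and note that $\|r_x\|_\infty\le CA$. With $s=y/h$,
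\begin{gather*}
\Phi_{xx}=r_{xx}\chi-2s\chi'\frac{r_xh_x}{h}+(s^2\chi''+2s\chi')\frac{rh_x^2}{h^2}-s\chi'\frac{rh_{xx}}{h},\\
\Phi_t=r_t\chi-s\chi'\frac{rh_t}{h}.
\end{gather*}
Lemma~\ref{geom} and \eqref{K} therefore give
\begin{align*}
\|\Phi_{xx}\|^2_{L^2(\Omega)}&\le C\int\Big(hr_{xx}^2+r_x^2\frac{h_x^2}{h}+\frac{r^2}{h}\Big(\frac{h_x^4}{h^2}+h_{xx}^2\Big)\Big)\le CA^2,\\
\|\Phi_t\|^2_{L^2(\Omega)}&\le C\int\Big(hr_t^2+\frac{r^2}{h}h_t^2\Big)\le C\big(\|r_t\|^2+A^2\big).
\end{align*}
These bound the first and the last term of $R[r]$. The second is at most $CD\|r_t\|$ by Lemma~\ref{vel}. For the third, we have
\begin{gather*}
u\otimes u:\nabla v=(u_1^2-u_2^2)\Phi_{xy}+u_1u_2(\Phi_{yy}-\Phi_{xx}),\\
|\Phi_{xy}|+|\Phi_{yy}|\le Ch^{-2}\big(|r|+h|r_x|\big).
\end{gather*}
By Lemma~\ref{vel}, its integral is at most $CD^2(\|r\|_\infty+\|hr_x\|_\infty)+CDA$. This proves \eqref{R}. Finally $|v|\le C(|r|/h+|r_x|)$, which gives \eqref{P}.
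\end{proof}

\subsection{Estimates for the auxiliary flux}
The next lemma shows that the coefficient $h^3$ in \eqref{aux} behaves like a constant, however small $\min h$ may be. For $\theta\in H^2(\T)$ and $0<\varepsilon\le1$, set
\[
\|\theta\|_\varepsilon^2:=\|\theta\|^2+\varepsilon\|h^{3/2}\theta_{xx}\|^2 .
\]

\begin{lemma}\label{coer}
With $C$ independent of $\varepsilon$,
\begin{equation}\label{interp}
\|h^{3/4}\theta_x\|\le C\varepsilon^{-1/4}\|\theta\|_\varepsilon,\qquad \|h^{1/2}\theta\|_\infty\le C\varepsilon^{-1/8}\|\theta\|_\varepsilon .
\end{equation}
There is $\varepsilon_0=\varepsilon_0(K,m)\in(0,1]$ such that for $\varepsilon\le\varepsilon_0$,
\begin{align}
\int\theta^2+\varepsilon\int\theta_{xx}(h^3\theta_x)_x&\ge\tfrac12\|\theta\|_\varepsilon^2,\label{co1}\\
\int\theta^2+\varepsilon\int\theta_{xx}(h^3\theta)_{xx}&\ge\tfrac12\|\theta\|_\varepsilon^2.\label{co2}
\end{align}
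\end{lemma}

\begin{proof}
Lemma~\ref{geom} gives
\begin{equation}\label{slow}
h^{1/2}|h_x|\le Ch^{5/6}\le Ch^{3/4},\qquad h^{-1/2}h_x^2\le Ch^{1/6}\le C .
\end{equation}
Hence
\[
\|h^{3/4}\theta_x\|^2=-\int\theta\Big(h^{3/2}\theta_{xx}+\frac32h^{1/2}h_x\theta_x\Big)\le\varepsilon^{-1/2}\|\theta\|_\varepsilon^2+C\|\theta\|\,\|h^{3/4}\theta_x\|,
\]
and the first bound in \eqref{interp} follows from Young's inequality. The second follows from
\[
\|h\theta^2\|_\infty\le\int h\theta^2+\int|(h\theta^2)_x|\le C\|\theta\|^2+C\|\theta\|\,\|h^{3/4}\theta_x\| .
\]

The left sides of \eqref{co1} and \eqref{co2} both have the form $\|\theta\|_\varepsilon^2+\varepsilon\int h^{3/2}\theta_{xx}W$, where respectively
\[
W=3h^{1/2}h_x\theta_x\qquad\text{and}\qquad W=6h^{1/2}h_x\theta_x+6h^{-1/2}h_x^2\theta+3h_{xx}h^{1/2}\theta .
\]
By \eqref{slow}, \eqref{interp} and $\|h_{xx}\|\le C$, we have $\|W\|\le C\varepsilon^{-1/4}\|\theta\|_\varepsilon$ in both cases. So the additional term is at most $C\varepsilon^{1/4}\|\theta\|_\varepsilon^2$ in absolute value, and we take $\varepsilon_0$ small.
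\end{proof}

We now fix $\varepsilon=\varepsilon(K,m,\alpha)\le\varepsilon_0$ so small that
\begin{equation}\label{eps}
\alpha\,\varepsilon^{1/2}\sup_{t<T}\|h(t)\|_\infty^{3/2}\le\tfrac14 .
\end{equation}
Constants may depend on this $\varepsilon$ from here on. For each $t<T$, divide \eqref{aux} by $\varepsilon h^3$. The Lax--Milgram theorem gives a unique solution $q(t)\in H^4(\T)$. We put
\[
d:=q-h_x=-\varepsilon h^3q_{xxxx}.
\]
Multiplying \eqref{aux} by $q_{xxxx}$ proves \eqref{G}, that is,
\begin{equation}\label{G2}
G=-\int h_{xx}q_{xxx}=\|q_{xx}\|^2+\varepsilon^{-1}\|h^{-3/2}d\|^2 .
\end{equation}

\begin{lemma}\label{static}
For all $t<T$,
\begin{align}
\|q\|_\infty+\|q_x\|+\|hq_x\|_\infty&\le C,\label{q1}\\
\|q_{xx}\|+\|q_x\|_\infty+\|h^{-1/2}q\|_\infty&\le CG^{1/2}.\label{q2}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Proof of \eqref{q1}.} Multiply \eqref{aux} by $-q_{xx}$ and integrate by parts. With $\theta=q_x$ we obtain
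\[
\int\theta^2+\varepsilon\int\theta_{xx}(h^3\theta_x)_x=\int h_{xx}\theta .
\]
By \eqref{co1}, $\|q_x\|_\varepsilon\le2\|h_{xx}\|\le C$. Together with \eqref{interp}, this bounds $\|q_x\|$ and $\|hq_x\|_\infty$. Since $\int h^{-3}d=0$, we have $q=h_x$ at some point. Hence $\|q\|_\infty\le C$.

\textbf{Proof of \eqref{q2}.} By \eqref{G2}, $\|q_{xx}\|+\|q_x\|_\infty+\|d\|\le CG^{1/2}$. As $q$ and $d$ have the same mean, and $h_x=q-d$, it follows that
\begin{equation}\label{flat}
\|q\|_\infty+\|h-m\|_\infty\le CG^{1/2}.
\end{equation}
This gives $|q|\le Ch^{1/2}G^{1/2}$ at every point where $h\ge m/2$.

Suppose now that $h(x)<m/2$. Then $G\ge c$ by \eqref{flat}. Choose $s=\pm h(x)^{1/2}$ with $sq(x)\le0$. On the interval between $x$ and $x+s$ we have $h\le s^2+C|s|\le C|s|$. Therefore
\[
\Big|\int_x^{x+s}d\,\Big|\le C\|h^{-3/2}d\|\,\Big|\int_x^{x+s}h^3\Big|^{1/2}\le CG^{1/2}s^2 .
\]
The positivity of $h$ yields
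\[
0<h(x+s)=h(x)+\int_x^{x+s}(q-d)\le s^2-|s|\,|q(x)|+CG^{1/2}s^2 .
\]
So $|q(x)|\le|s|(1+CG^{1/2})\le Ch(x)^{1/2}G^{1/2}$.
\end{proof}

The following estimate takes the place of the damping of the beam. It is the counterpart of the bound on $v_t$ in \cite[Lemma 3.1]{Park}.

\begin{lemma}\label{time}
For every $T'<T$, we have $q\in L^\infty(0,T';H^4)\cap W^{1,\infty}(0,T';H^2)$. For a.e. $t$,
\begin{equation}\label{qt}
\|q_t\|+\|h^{3/2}q_{txx}\|\le C\big(D+G^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
On $[0,T']$ the function $h$ has a positive lower bound, so $q$ is bounded in $H^4$ by \eqref{aux} and \eqref{q1}. Put $a=(\varepsilon h^3)^{-1}$, and let a tilde denote evaluation at a second time $\tilde t$. Subtracting the equations at the two times gives, for $\eta\in H^2(\T)$,
\[
\int(q-\tilde q)_{xx}\eta_{xx}+\int a(q-\tilde q)\eta=-\int(h-\tilde h)(a\eta)_x-\int(a-\tilde a)\,\tilde d\,\eta .
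\]
Since $h$ is Lipschitz in time with values in $L^2$, the right side is at most $C_{T'}|t-\tilde t|\,\|\eta\|_{H^1}$. The choice $\eta=q-\tilde q$ shows that $q$ is Lipschitz with values in $H^2$.

For a.e. $t$ we may thus divide by $t-\tilde t$ and let $\tilde t\to t$. With $\theta=q_t$ and $a_t=-3ah_t/h$, this gives
\[
\int\theta_{xx}\eta_{xx}+\int a\theta\eta=-\int h_t(a\eta)_x+3\int\frac{ah_td}{h}\eta .
\]
Take $\eta=\varepsilon h^3\theta\in H^2$. By \eqref{flux} we have $-\int h_t\theta_x=-\int Q\theta_{xx}$, so \eqref{co2} yields
\begin{align*}
\tfrac12\|\theta\|_\varepsilon^2&\le-\int Q\theta_{xx}+3\int\frac{h_td\,\theta}{h}\\
&\le\|h^{-3/2}Q\|\,\|h^{3/2}\theta_{xx}\|+3\|h_t\|\,\|h^{-3/2}d\|\,\|h^{1/2}\theta\|_\infty .
\end{align*}
By Lemma~\ref{vel}, \eqref{K}, \eqref{G2} and \eqref{interp}, the right side is at most $C(D+G^{1/2})\|\theta\|_\varepsilon$.
\end{proof}

\subsection{The differential inequality}
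Set $\kappa=0$ in case (P) and $\kappa=1$ in case (C).

\begin{proposition}\label{main}
There is an admissible flux $r$, equal to $q$ in case \textup{(P)}, such that $|P[r]|\le N+C$ and
\begin{equation}\label{ly}
\frac{d}{dt}\big(6N+P[r]\big)+\frac12G\le C\big(\kappa+D^2+\|g\|^2\big)
\end{equation}
in the sense of distributions on $(0,T)$.
\end{proposition}

\begin{proof}
\textbf{The periodic case.} By Lemma~\ref{time}, $q$ is admissible. We examine the terms of \eqref{id} with $r=q$. By \eqref{flux}, the viscous term is
\[
12\int\frac{Qq}{h^3}=6N'+12\int\frac{Qd}{h^3},\qquad\text{and}\qquad\Big|\int\frac{Qd}{h^3}\Big|\le CDG^{1/2}.
\]
The bending term $-\int h_{xx}q_{xxx}$ equals $G$. By \eqref{G2} and \eqref{eps}, the tension term satisfies
\[
-\alpha\int h_xq_{xx}=\alpha\|q_x\|^2+\alpha\int d\,q_{xx}\ge-\tfrac14G .
\]
For the inertia of the beam, \eqref{flux}, Lemma~\ref{vel} and \eqref{qt} give
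\[
\Big|\int h_tq_{xt}\Big|=\Big|\int Qq_{txx}\Big|\le\|h^{-3/2}Q\|\,\|h^{3/2}q_{txx}\|\le CD\big(D+G^{1/2}\big).
\]
Finally, \eqref{R}, Lemma~\ref{static} and \eqref{qt} give
\[
|R[q]|+\Big|\int gq_x\Big|\le CD^2+C\big(D+\|g\|\big)G^{1/2}.
\]
Adding these estimates and using Young's inequality proves \eqref{ly}. By \eqref{P} and \eqref{q1}, we also have $|P[q]|\le C(N^{1/2}+1)\le N+C$.

\textbf{The clamped case.} We have $h=1$ on $\Z$ and $|h_x|\le C$. So there is $x_0\in(0,1/4)$, depending only on $K$, such that $h\ge1/2$ on $J=\{\operatorname{dist}(x,\Z)<x_0\}$ at all times. Fix $\zeta\in C_c^\infty(J)$ with $0\le\zeta\le1$ and $\zeta=1$ near $\Z$. Put
\[
q^\flat:=\zeta q,\qquad r:=q-q^\flat .
\]
Then $r$ is admissible. On $J$, \eqref{aux} and \eqref{q1} give $|q|+|q_{xxxx}|\le C$, and the weight in \eqref{qt} is bounded below. Therefore
\[
\|q^\flat\|_{H^3}\le C,\qquad\|q_t^\flat\|_{H^2}\le C\big(D+G^{1/2}\big).
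\]
The five integrals on the left of \eqref{id} are linear in $r$. Their values at $q$ are estimated as before. Their values at $q^\flat$, which is supported where $h\ge1/2$, are bounded by
\[
C\big(1+D+\|g\|\big)+CD\big(D+G^{1/2}\big).
\]
The bound \eqref{R} for $R[r]$ exceeds the one used for $R[q]$ by at most the same amount. Young's inequality now gives \eqref{ly} with $\kappa=1$. The bound on $P[r]$ follows as before, since $|r|\le|q|$ and $\|r_x\|\le C$.
\end{proof}

\section{Absence of contact under an arbitrary load}\label{contact}

\begin{proof}[Proof of Theorem~\ref{thm1}]
For $T'<T$, let $S$ be the essential supremum of $E$ on $(0,T')$. The energy inequality gives
\[
S\le CE_0+CS^{1/2}T^{1/2}\|g\|_{L^2((0,T)\times I)}
\]
with a numerical constant $C$, and the same bound for $\int_0^{T'}D^2$. Hence \eqref{K} holds with $K$ depending only on $E_0$, $T$ and $\|g\|_{L^2}$. If $g=0$, then $K$ depends only on $E_0$.

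Integrate \eqref{ly} and use $|P[r]|\le N+C$. For a.e. $0<s<t<T$,
\[
5N(t)\le7N(s)+C\Big(1+\kappa t+\int_0^t\|g\|^2\Big).
\]
The function $N$ is continuous on $[0,T)$, so this holds for all $t<T$ and we may let $s\to0$. By Lemma~\ref{geom},
\begin{equation}\label{low}
\min_xh(t,x)\ge c\Big(1+N(0)+\kappa t+\int_0^t\|g\|^2\Big)^{-3}.
\end{equation}
Since $N(0)\le2/\min h_0$, both claims follow.
\end{proof}

The growing term $\kappa t$ in \eqref{low} cannot simply be removed.

\begin{proposition}\label{inf}
In case \textup{(C)}, let $\alpha=0$, $g=0$ and $m\le7/15$. Then every weak solution on $[0,\infty)$ satisfies $\inf_{t,x}h=0$.
\end{proposition}

\begin{proof}
Suppose that $h\ge\delta>0$. Take a time independent $r\in C_c^\infty(0,1)$ in Lemma~\ref{test}. Then $P[r]$ is bounded and
\[
\Big|\frac d{dt}P[r]-\int h_{xx}r_{xxx}\Big|\le C_{r,\delta}(D+D^2).
\]
Since $D\in L^2(0,\infty)$, the averages $\bar h(t)=t^{-1}\int_0^th$ satisfy $\int\bar h_{xx}r_{xxx}\to0$ as $t\to\infty$. They are bounded in $H^2$. A weak limit $h_\infty$ along a subsequence is therefore a polynomial of degree at most four on $(0,1)$. It is clamped, has mean $m$, and satisfies $h_\infty\ge\delta$. The first two conditions force
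\[
h_\infty=1-30(1-m)x^2(1-x)^2 .
\]
Then $h_\infty(1/2)=1-\frac{15}8(1-m)\le0$, a contradiction.
\end{proof}

\section{Uniform separation and convergence for a periodic beam}\label{long}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Here $\kappa=0$ and $g=0$, so \eqref{K} holds with $K=2E_0$ for every $T\le\infty$. The argument leading to \eqref{low} gives $h\ge c$ on $[0,T)\times\T$, with $c$ independent of $T$. In the rest of the proof $T=\infty$, and constants may also depend on $\min h_0$.

Once the gap is uniformly open, the standard multiplier $h-m$ recovers the elastic energy. Let $r$ be the function with zero mean such that $r_x=m-h$. It is admissible, and $r_{xt}=-h_t$. By the Poincar\'e inequality and Lemma~\ref{vel},
\[
\|r\|_{H^3}\le C\|h_{xx}\|\le C,\qquad\|r_t\|\le CD .
\]
For this flux, \eqref{id} reads
\[
\frac d{dt}P[r]+\|h_{xx}\|^2+\alpha\|h_x\|^2=\|h_t\|^2-12\int\frac{Qr}{h^3}+R[r].
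\]
Since $h\ge c$, the right side is at most $CD^2+CD\|h_{xx}\|$. Lemma~\ref{vel} also gives $E\le C(D^2+\|h_{xx}\|^2)$. Together with \eqref{P}, we arrive at
\begin{equation}\label{dec}
\frac d{dt}P[r]+cE\le CD^2,\qquad|P[r]|\le CE .
\end{equation}
Integrating in time and using the energy inequality, we get $\int_0^\infty E\le CE_0$.

The function $t\mapsto\|h(t)-m\|^2$ is thus integrable. It is also Lipschitz, so it tends to zero. Interpolation with the uniform $H^2$ bound gives $h(t)\to m$ in $C^1$.

Assume finally \eqref{strong}, and put $H=\Lambda E+P[r]$ with $\Lambda$ larger than twice the constant $C$ in \eqref{dec}. Then $H$ is comparable to $E$. By \eqref{strong} and \eqref{dec}, there is $\lambda>0$ such that
\[
H(t)+\lambda\int_s^tH\le H(s)\qquad\text{for a.e. $s>0$ and a.e. $t>s$}.
\]
As $H\le CE_0$, Lemma~\ref{odelem} gives $E(t)\le CE_0e^{-\lambda t}$ for a.e. $t$.
\end{proof}

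\appendix
\section{An ODE estimate}\label{ode}

\begin{lemma}\label{odelem}
Let $\lambda>0$ and let $H:(0,\infty)\to[0,A]$ be measurable. Suppose that $H(t)+\lambda\int_s^tH\le H(s)$ for a.e. $s>0$ and a.e. $t>s$. Then $H(t)\le C_\lambda Ae^{-\lambda t}$ for a.e. $t>0$.
\end{lemma}

\begin{proof}
The function $Y(s)=\int_s^\infty H$ satisfies $\lambda Y\le H=-Y'$ almost everywhere. Hence $Y(s)\le\lambda^{-1}Ae^{-\lambda s}$. By Fubini's theorem, for a.e. $t\ge1$ we have $H(t)\le H(s)$ for a.e. $s\in(t-1,t)$. So $H(t)\le Y(t-1)$. For $t<1$ we use $H\le A$.
\end{proof}

\end{document}
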